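# A Gap Theorem for the Complexity of Unions in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Which geometric objects have a union of small complexity? For $n$ objects of constant description complexity in $\mathbb R^d$, the trivial bound is $O(n^d)$, and it is attained by a grid of thin slabs. Bounds close to $n^{d-1}$ have been proved for one class at a time: pseudo-disks, fat planar objects, cylinders, fat tetrahedra. We show for $d=2$ and $d=3$ that grids are the only obstruction. Every class that is closed under taking subcollections has union complexity either $\Theta(n^d)$ or $O(n^{d-1+\varepsilon})$ for every $\varepsilon>0$. The second case occurs as soon as the number of holes is $o(n^d)$. As consequences, we obtain nearly quadratic bounds for unions of cones and of tori, for the number of changes in the union of moving pseudo-disks, and for the free space of a curved convex robot that translates and rotates.

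## 1 Introduction

How complicated can the union of geometric objects be? For two simple polygons, Ackerman, Keszegh, and Rote [2] determined the maximum number of boundary intersections up to an additive constant, and Ackerman [1] and Bakaev [8] recently found the exact value. In the extremal examples, the thin spikes of one polygon are laid across those of the other. We study the question for many objects, each of constant complexity, and we show that this crosswise pattern is the only cause of large complexity.

An *object* is a semi-algebraic set in $\mathbb R^d$ that is the closure of its interior. It has *complexity at most $b$* if it is a Boolean combination of at most $b$ polynomial inequalities of degree at most $b$. Collections of objects are always assumed to be in general position (see Section 3). A *vertex* of the union is a common point of the boundaries of $d$ objects that lies in no other object. A *hole* is a bounded component of the complement of the union. A union of $n$ objects with $V$ vertices has $O(V+n^{d-1})$ faces of all dimensions, so it suffices to count vertices.

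A *$t$-grid* is a collection of $dt$ objects, divided into $d$ *rows* of $t$ objects, such that every choice of one object from each row yields a vertex of the union of these $dt$ objects. For example, $d$ crossing families of thin parallel slabs form a grid. Grids have $\Theta(n^d)$ vertices.

Much work has gone into finding conditions that save a factor of almost $n$; see the survey [3]. In the plane, linear or nearly linear bounds are known for pseudo-disks [17], fat triangles [21], and locally fat objects [5]. In space, nearly quadratic bounds are known for cylinders [4, 12], $\kappa$-round objects [6], and fat tetrahedra [13]. Each proof exploits the particular shape of the objects. If one assumes only that there is no $t$-grid, a theorem of Erdős [11] gives $O(n^{d-1/t^{d-1}})$ vertices. We show that this assumption gives almost the full saving.

**Theorem 1.** *For all $b$, $t$ and $\varepsilon>0$ there is a constant $C$ with the following property. Consider $n$ objects of complexity at most $b$ in $\mathbb R^d$, no $dt$ of which form a $t$-grid.*

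- *If $d=2$, their union has at most $Cn^{1+\varepsilon}$ vertices.*
- *If $d=3$, their union has at most $Cn^{\varepsilon}I\le Cn^{2+\varepsilon}$ vertices, where $I$ is the number of pairs of objects whose boundaries meet.*

Grids can in turn be detected by counting holes.

**Theorem 2.** *Let $d\in\{2,3\}$, and let $\mathcal C$ be a class of finite collections of objects of complexity at most $b$ in $\mathbb R^d$ that is closed under taking subcollections. Then exactly one of the following holds.*

1. *For every $\varepsilon>0$, the union of every collection of $n$ objects in $\mathcal C$ has complexity $O(n^{d-1+\varepsilon})$.*
2. *For every $s$, the class contains an $s$-grid, and it contains a collection of $ds$ objects whose union has at least $s^d-O(s^{d-1})$ holes.*

Thus any bound of $o(n^d)$, on the number of vertices or merely on the number of holes, improves itself to $O(n^{d-1+\varepsilon})$. The factor $n^\varepsilon$ cannot be dropped altogether: the regions below $n$ segments enclose no holes, but their union can have $\Omega(n\alpha(n))$ vertices [25].

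Grids in space can also be excluded by looking at planar cross-sections.

**Theorem 3.** *For all $b$ and $s$ there is a $t$ such that every $t$-grid of objects of complexity at most $b$ in $\mathbb R^3$ has infinitely many horizontal cross-sections that contain an $s$-grid.*

Regard the height as time. Theorems 1 and 3 then say that planar objects with subquadratic union complexity undergo only $O(n^{2+\varepsilon})$ changes of their union when they move and deform algebraically.

**Corollary 4.** *For objects and motions of bounded complexity, each of the following quantities is $O(n^{2+\varepsilon})$:*

- *(a) the number of combinatorial changes in the union of $n$ moving planar objects that are pseudo-disks at all times, or locally $\gamma$-fat at all times, for a fixed $\gamma>0$;*
- *(b) the complexity of the free space of a convex robot that translates and rotates in the plane among $n$ disjoint convex obstacles;*
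- *(c) the complexity of the union of $n$ tubes of arbitrary radii around compact semi-algebraic curves, and in particular of $n$ solid tori;*
- *(d) the complexity of the union of $n$ solid circular cones of arbitrary apertures.*

Part (b) was known for polygons [18], and part (c) for straight tubes [12]. We are not aware of published nearly quadratic bounds in the generality stated here.

Our constants come from Ramsey's theorem and are enormous. The proof uses planarity on the boundaries of the objects, and it does not settle the case $d\ge4$.

## 2 Overview of the Proof

The planar case of Theorem 1 follows from the spatial one. In space, we start with the $O(I)$ arcs in which pairs of boundaries meet. They cross at the vertices of the union, and at many other points that are covered by objects. We remove covered parts of the arcs in rounds. In each round the number of crossings per arc drops by a large factor, while the number of arcs grows by a much smaller one.

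A round has two steps. First, planar separators divide the arcs on each boundary into small clusters (Lemma 7). Second, we arrange the objects that occur in a cluster into Ramsey-homogeneous sequences, and we remove from each boundary the part that is covered by its neighbors in such a sequence. Neighbors behave alike (Lemma 5). Hence a typical crossing that survived this step would repeat itself among the neighbors and produce a grid (Lemma 6).

The main difficulty is that an object occurs in many clusters, and we cannot afford to use its neighbors from all of them. A random sample of arcs decides which neighbors are used on which part of its boundary (Lemma 8). Theorems 2 and 3 are proved in Sections 8 and 9.

Giving up control of the constants in exchange for Ramsey-type structure is also the strategy of [2]. Lemma 5 is a finite form of a standard fact from model theory, the bounded alternation along indiscernible sequences [24]. For curves without interior, linear bounds under a forbidden $K_{t,t}$ are due to Pach and Sharir [22] and, by means of separators, to Fox and Pach [14]. Those results restrict all crossings, whereas here the boundaries may all cross one another. Passing from holes to vertices goes back, for fat triangles, to [21].

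## 3 General Assumptions and Notations

We use the following standard facts [10, 20]. A set defined by a first-order formula of bounded length from sets of bounded complexity has bounded complexity. It has bounded Betti numbers, and its connected components have bounded complexity. Set systems defined in this way have bounded VC-dimension.

The boundary of each object is stratified into $O(1)$ smooth cells of bounded complexity. *General position* means that cells of distinct objects, taken in any number, meet transversally. Generic small translations achieve this. Vertices, and hence grids, persist under small translations.

In Sections 3–6 we have $d=3$, the collection contains no $t$-grid, and the constants in $O(\cdot)$ depend only on $b$ and $t$. The two-dimensional cells are called *sheets*. Each sheet is homeomorphic to the plane. No four boundaries have a common point. Three boundaries have at most $\mu=O(1)$ common points, and each of these *triple points* lies on three sheets.

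**Networks.** Two sheets of different objects meet in a smooth curve with $O(1)$ components. In this curve we choose $O(1)$ disjoint compact Jordan arcs whose interiors contain all its triple points. These $O(I)$ arcs form the *initial network*. A *network* is a finite set of compact arcs, obtained from the initial network by removing parts of arcs, such that:

- (N1) Every point on two arcs is an interior point of three arcs. Such a point is called a *node*.
- (N2) Every vertex of the union is a node.

To *cut* an arc means to remove a tiny open piece between two consecutive nodes. This preserves (N1) and (N2), and it increases the number of arcs by one.

**Clusters.** A network is *$k$-clustered* if the arcs on each sheet are partitioned into *clusters* of at most $k$ arcs, such that arcs in different clusters of the same sheet are disjoint. Every arc then belongs to two clusters, one on each of its sheets, and it has at most $\mu k$ nodes. Every node belongs to three clusters.

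The *owner* of a cluster is the object on whose boundary it lies. Each arc of the cluster lies on the boundary of one further object. These at most $k$ further objects form the *list* of the cluster.

**Classical tools.**

- *Separators* [19]. A planar graph with $x$ vertices and nonnegative vertex weights has a set of $O(\sqrt x)$ vertices whose removal leaves two mutually nonadjacent parts, each with at most $2/3$ of the total weight. If the degrees are bounded and $q\ge1$, one can delete $O(x/q)$ edges so that every component has at most $q^2$ vertices.
- *Nets* [20]. In a set system of bounded VC-dimension on $k$ elements, a random $r$-element subset meets all sets with more than $O((k/r)\log r)$ elements, with probability at least $1/2$.
- *Single faces* [15, 23]. In an arrangement of $q$ Jordan arcs in the plane, any two of which meet at most $\mu$ times, each face has $O(\lambda_{\mu+2}(q))=O(q\log(q+1))$ edges.

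## 4 An Auxiliary Lemma on Sequences of Objects

Set $T=3t$. A *patch* is the boundary of an object minus the interiors of at most $2T-2$ other objects. A *test* is the intersection of two patches.

In a sequence $K_1,\dots,K_M$ of distinct objects, the *neighbors* of $K_i$ are the objects $K_j$ with $0<|i-j|<T$. The *patch of $K_i$*, denoted by $S_i$, is $\partial K_i$ minus the interiors of its neighbors. A test *switches at $i$* if it meets exactly one of $S_i$ and $S_{i+1}$.

**Lemma 5.** *There is a constant $A=A(b,t)$ with the following property. For every $M$ there is an $M'=M'(b,t,M)$ such that every set of objects can be partitioned into sequences of length $M$ and a remainder of fewer than $M'$ objects, in such a way that every test switches at most $A$ times in each sequence.*

*Proof.* By bounded VC-dimension, there is a constant $D$ such that no $D$ patches admit all $2^D$ patterns of being met or missed by a test.

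Order the objects arbitrarily. An increasing tuple of $D(2T-1)$ objects consists of $D$ consecutive windows of length $2T-1$. Each window defines a patch: the boundary of its middle object minus the interiors of the others. Color the tuple by the set of patterns in $\{0,1\}^D$ that tests induce on these $D$ patches. No color is the full set $\{0,1\}^D$. By Ramsey's theorem, for a suitable $M'$, any $M'$ objects contain an increasing sequence of length $M$ all of whose tuples have the same color. We extract such sequences as long as possible.

Suppose that a test switches more than $A:=2T(D+1)$ times in one of them. Then it switches at $D$ positions $i_1<\dots<i_D$ in the range $[T,M-T]$ that are at least $2T$ apart. Given any pattern in $\{0,1\}^D$, we can choose $j_h\in\{i_h,i_h+1\}$ so that the test induces this pattern on $S_{j_1},\dots,S_{j_D}$. The windows centered at $j_1,\dots,j_D$ are disjoint, so the pattern belongs to the common color. Thus this color is the full set, a contradiction. ∎

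We always take $M$ to be a multiple of $T$, and we divide each sequence into *blocks* of $T$ consecutive objects. A test *splits* a block if it meets some but not all patches of the block. A test splits at most $A$ blocks of each sequence.

The next lemma is the only place where we use the absence of grids.

**Lemma 6.** *Consider three blocks from arbitrary sequences. If some three patches, one from each block, have a common point, then one of the blocks is split by a test $S'\cap S''$, where $S'$ and $S''$ are patches of the other two blocks.*

*Proof.* Otherwise we can exchange the three patches one at a time without losing the property that they have a common point. So all $T^3$ triples of patches have a common point.

Since $T=3t$, we can select $t$ objects from each block so that the $3t$ selected objects are distinct. Take one selected object from each block, and a common point of their patches. Any two members of a block are neighbors, so this point is interior to no selected object. By general position it lies on no fourth boundary. Hence the selected objects form a $t$-grid, a contradiction. ∎

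## 5 Dividing a Network into Clusters

**Lemma 7.** *There is an absolute constant $k_0$ such that, for every $k\ge k_0$, a network with $N$ arcs and $X$ nodes can be turned into a $k$-clustered network with $O(N+X/k)$ arcs.*

*Proof.* Discard the arcs without nodes. On each sheet, the nodes and the subarcs between consecutive nodes form a plane graph of maximum degree four. Let $q=k/(12c)$, where $c$ is a sufficiently large absolute constant. After $O(X/q)$ cuts, every component on every sheet has at most $q^2$ nodes. We take these components as preliminary clusters. There are now $N_1=O(N+X/k)$ arcs.

As long as some cluster has $m>k$ arcs, we divide it as follows. Each of its arcs gives one unit of weight to one of its nodes, so every node has weight at most two. Take a separator with $O(q)$ nodes. By the choice of $c$, it has weight at most $m/3$ and at most $cq$ incident edges. The heavier of the two remaining parts has weight between $m/3$ and $2m/3$. We cut the edges that leave this part, and we obtain two clusters with at least $k/3$ arcs each. In the second cluster of an arc that is cut, we replace the arc by its pieces.

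Each step adds at most $cq=k/12$ arcs, and it increases the number of clusters with at least $k/3$ arcs. Every arc is in two clusters, so after $j$ steps
$$jk/3\le 2(N_1+jk/12).$$
Hence $j\le 12N_1/k$, and the process ends with at most $2N_1$ arcs. ∎

## 6 The Principal Thinning Lemma

**Lemma 8.** *For every sufficiently large integer $r$ there is a $k_1=k_1(b,t,r)$ such that, for $k\ge k_1$, every $k$-clustered network with $N$ arcs can be reduced to a network with*
$$O(N\log^2r)\ \text{arcs}\qquad\text{and}\qquad O\!\left(kN\,\frac{\log^3r}{r}\right)\ \text{nodes}.$$
*The implied constants do not depend on $r$.*

The proof occupies this section. Choose $\delta>0$, then a multiple $M$ of $T$, and then $k_1$, such that
$$4\mu\delta\sum_{\ell=0}^{r}(\mu r)^\ell\le\frac1r,\qquad \frac{r^2T^3A}{M}\le\frac\delta2,\qquad k_1\ge\max\{r,\,2M'/\delta\}.\tag{1}$$
Apply Lemma 5 to the list of every cluster. The resulting sequences and blocks are fixed from now on. Arcs, nodes and clusters refer to the given network, unless stated otherwise.

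### 6.1 Sampling and Labeling

Independently for each cluster, add dummy elements until it has exactly $k$ elements, and draw a random $r$-element subset. The arcs that are drawn form the *sample* of the cluster. By the theorem on nets, there is a number $g=O((k/r)\log r)$, $g\ge1$, for which the following holds with probability at least $1/2$:

> Every open subarc of an arc of the cluster that is crossed by no sample arc contains at most $g$ nodes.

We condition each sample on this event. The samples remain independent. Any $\ell$ given arcs of a cluster are all in its sample with probability at most $2(r/k)^\ell$.

Fix a cluster $\Sigma$, and identify its sheet with the plane. An *island* of $\Sigma$ is a connected component of the union of its sample arcs. An island *encloses* all points that are not in its unbounded face, including its own points. The boundary of that face is its *shore*. The islands that enclose a given point are nested. The *label* of a node in $\Sigma$ is the innermost island of $\Sigma$ that encloses it. If there is no such island, the label is empty.

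Let $Y$ be the number of nodes on shores, summed over all clusters. The shore of an island with $q$ arcs has $O(q\log r)$ edges, and each edge has at most $g+2$ nodes. The expected total size of the samples is at most $4Nr/k$. Therefore
$$\mathbb E\,Y=O(N\log^2r).\tag{2}$$

**Observation 9.** *If two consecutive nodes of an arc of $\Sigma$ have different labels in $\Sigma$, then one of them lies on a shore.*

*Proof.* Some island encloses exactly one of the two nodes. The arc is then not part of this island, and its closed subarc between the nodes meets the shore. It can do so only at a node. ∎

A node of $\Sigma$ is *anchored* in $\Sigma$ if its label is an island that is met by one of the two arcs of $\Sigma$ through the node.

**Observation 10.** *At most $g(2N+4Y)$ nodes fail to be anchored in one of their clusters.*

*Proof.* A node on a sample arc is anchored. Let $x$ be another node of $\Sigma$, and let $\beta$ be an arc of $\Sigma$ through $x$. If $\beta$ meets no sample arc, it has at most $g$ nodes. This case accounts for at most $2Ng$ nodes in total.

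Otherwise, follow $\beta$ from $x$ to a first point $y$ on an island $\Lambda$. Every other island that encloses $x$ also encloses $y$, and hence all of $\Lambda$. So if $\Lambda$ encloses $x$, then $\Lambda$ is the label of $x$, and $x$ is anchored. If $\Lambda$ does not enclose $x$, then $y$ lies on its shore. A given $y$ is reached in this way from at most $g$ nodes in each of four directions. ∎

### 6.2 Removing Covered Parts

In every island $\Lambda$ of a cluster $\Sigma$ we select one arc, its *root*, by some fixed rule. The root belongs to a second cluster $\Sigma'$, and the owner $K$ of $\Sigma$ is in the list of $\Sigma'$. The *neighbors* and the *block* of $\Lambda$ are defined to be the neighbors and the block of $K$ in that list. If $K$ is in the remainder of that list, then $\Lambda$ has no neighbors and no block.

A node is *dead in $\Sigma$* if its label in $\Sigma$ is an island and the node lies in the interior of a neighbor of this island. A node *survives* if it is dead in none of its three clusters.

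We first cut every arc wherever the label changes in one of its two clusters. By Observation 9, this gives at most $N+4Y$ pieces. On each piece both labels are constant. The nodes of the piece that are dead in one of its two clusters are therefore the nodes in a fixed set of bounded complexity, and they form $O(1)$ runs of consecutive nodes. We cut these runs off and delete them. There remain $O(N+Y)$ arcs.

A surviving node keeps all three of its arcs. A node that is dead in some cluster loses both of its arcs in that cluster, so at most one arc still passes through it. This proves (N1). A vertex of the union is interior to no object, so it survives, and (N2) holds. We have obtained a network whose nodes are exactly the surviving nodes.

### 6.3 Counting the Survivors

The *tests of an arc $\gamma$* are the sets $S'\cap S''$, where $S'$ is a patch of the block of an island in one cluster of $\gamma$, and $S''$ is a patch of the block of an island in its other cluster. There are at most $r^2T^2$ of them. They depend only on the samples of the two clusters of $\gamma$.

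An object in a list is *critical for $\gamma$* in that list if it is in the remainder, or if its block is split by a test of $\gamma$. A list has at most $k/M$ sequences. By Lemma 5 and (1), the number of objects that are critical for $\gamma$ in any one list is at most
$$M'+r^2T^2\cdot\frac kM\cdot AT\le\delta k.\tag{3}$$

An *itinerary* of length $\ell\ge0$ consists of a cluster $\Sigma$, distinct arcs $\beta_0,\dots,\beta_\ell$ of $\Sigma$, and nodes $x_0\in\beta_0$ and $x_i\in\beta_{i-1}\cap\beta_i$ for $1\le i\le\ell$. It *starts* at $x_0$. We write $K$ for the owner of $\Sigma$, $\Sigma_i$ for the second cluster of $\beta_i$, and $\gamma_i$ for the arc through $x_i$ that is not in $\Sigma$. The itinerary is *bad* if

- (i) $K$ is critical for $\gamma_0$ in the list of $\Sigma_\ell$, and
- (ii) $\beta_1,\dots,\beta_\ell$ belong to the sample of $\Sigma$.

**Proposition 11.** *Every surviving node $x$ that is anchored in all three of its clusters is the start of a bad itinerary of length at most $r$.*

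*Proof.* The three labels of $x$ are islands. If one of them has no block, call it $\Lambda$. Otherwise, since $x$ survives, it lies on a patch from each of the three blocks. By Lemma 6, one of these blocks is split by a test formed from the other two. In this case let $\Lambda$ be the label whose block is split.

Let $\Sigma$ be the cluster of $\Lambda$, and let $\gamma_0$ be the arc through $x$ that is not in $\Sigma$. The clusters of $\gamma_0$ are the other two clusters of $x$. In both cases, therefore, the owner of $\Sigma$ is critical for $\gamma_0$ in the list of the second cluster of the root of $\Lambda$.

Since $x$ is anchored, some arc $\beta_0$ of $\Sigma$ through $x$ meets $\Lambda$. A shortest chain of crossing arcs from $\beta_0$ through arcs of $\Lambda$ to the root gives the required itinerary. ∎

**Proposition 12.** *The expected number of bad itineraries of length at most $r$ is at most $kN/r$.*

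*Proof.* Arcs that cross on a sheet are in the same cluster of that sheet. Hence $\gamma_0\in\Sigma_0$, and for $i\ge1$ the two clusters of $\gamma_i$ are $\Sigma_{i-1}$ and $\Sigma_i$. Call
$$(\gamma_0,\Sigma_0,\gamma_1,\Sigma_1,\dots,\gamma_\ell,\Sigma_\ell)$$
the *shadow* of the itinerary. There are $2N$ choices for $(\gamma_0,\Sigma_0)$ and at most $k$ choices for each further pair $(\gamma_i,\Sigma_i)$. So there are at most $2Nk^\ell$ shadows.

Given the shadow, (3) leaves at most $\delta k$ choices for an owner $K$ that satisfies (i). Given $K$ as well, there are at most $\mu$ choices for each $x_i\in\gamma_i\cap\partial K$, and these choices determine the itinerary. Thus, for every outcome of the sampling, at most $2Nk^\ell\cdot\delta k\cdot\mu^{\ell+1}$ itineraries of length $\ell$ satisfy (i).

For a fixed itinerary, (i) depends only on the samples of the two clusters of $\gamma_0$, and (ii) depends only on the sample of $\Sigma$. These are three different clusters, so the two events are independent. Event (ii) has probability at most $2(r/k)^\ell$. The expected number of bad itineraries of length $\ell$ is therefore at most $4\mu\delta(\mu r)^\ell\,kN$. Now sum over $\ell$ and use (1). ∎

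By (2), Observation 10, and Propositions 11 and 12, the expected number of surviving nodes is $O(kN\log^3r/r)$. By (2), the expected number of new arcs is $O(N\log^2r)$. By Markov's inequality, in some outcome neither number exceeds three times its expectation. This proves Lemma 8. ∎

## 7 Proof of Theorem 1

### 7.1 Three Dimensions

Apply Lemma 8 to a $k$-clustered network with $N$ arcs, and then apply Lemma 7 with $k'=\lceil k/\sqrt r\rceil$. We enlarge $k_1$ so that $k'\ge k_0$. The result is a $k'$-clustered network with at most $BN\log^2r$ arcs, where $B$ depends only on $b$ and $t$. Fix $r$ so large that $(B\log^2r)^3\le r^\varepsilon$ and that $k'\le k/r^{1/3}$ whenever $k\ge r$.

The initial network has $O(I)$ arcs. With one cluster per sheet, it is $k$-clustered for some $k=O(n)$. After at most $3\log_r k$ rounds, the cluster size is below $k_1$, and the number of arcs is at most
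$$O(I)\cdot(B\log^2r)^{3\log_rk}=O(In^\varepsilon).$$
Each arc now has at most $\mu k_1$ nodes, and every vertex of the union is a node. This gives the bound.

### 7.2 Two Dimensions

Let $n$ planar objects without a $t$-grid have a union with $V$ vertices. Replace each object $K$ by the prism $K\times\mathbb R$, and add $n$ disjoint horizontal slabs. The union of these $2n$ objects has $2nV$ vertices.

Every triple point involves two prisms and one slab. Hence a $t$-grid among the new objects would have one row of slabs and two rows of prisms, and the prisms would project to a planar $t$-grid. So there is no such grid, and $2nV=O(n^{2+\varepsilon})$. ∎

## 8 Proof of Theorem 2

If for some $t$ the class contains no $t$-grid, Theorem 1 gives the first alternative. Otherwise it contains grids of all sizes, which excludes the first alternative. It remains to find the holes.

We need two more classical results.

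- *Zones* [16, 23]. For $d\le3$, consider an arrangement of $n$ hypersurface patches of bounded complexity in $\mathbb R^d$. The cells that meet one further such patch have total complexity $O(n^{d-1+\varepsilon})$.
- *Erdős's theorem* [11]. For fixed $s$ and large $n$, every $d$-uniform hypergraph with $n$ vertices and at least $n^{d-1/s^{d-1}}$ edges contains a complete $d$-partite hypergraph with $s$ vertices in each class.

For each of the $t^d$ choices of objects in a $t$-grid, we fix one corresponding vertex, its *witness*.

**Lemma 13.** *For every $\varepsilon>0$ and all large $t$, the union of a $t$-grid has $\Omega(t^{d-d\varepsilon})$ holes.*

*Proof.* We sum over zones, as in [7]. Near a witness, the complement of the union is a single curved orthant. Assign the witness to the component $H$ of the complement that contains this orthant. Let $m_H$ be the number of witnesses assigned to $H$.

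For each object $K$, the components with a witness on $\partial K$ have $O(t^{d-1+\varepsilon})$ witnesses altogether. Indeed, $t^{d-1}$ witnesses lie on $\partial K$, and the others are vertices of the zone of $\partial K$. The witnesses of $H$ involve at least $m_H^{1/d}$ objects. Summing over $K$ gives
$$\sum_H m_H^{1+1/d}=O(t^{d+\varepsilon}).$$

The unbounded components lie in the zone of a large sphere. So for large $t$, the holes have at least $t^d/2$ witnesses. If there are $h$ holes, Hölder's inequality yields $(t^d/2)^{1+1/d}\le h^{1/d}\cdot O(t^{d+\varepsilon})$, as claimed. ∎

To remove the loss in the exponent, we describe holes algebraically, using the Mayer–Vietoris spectral sequence as in [9]. Intersect all objects with a closed ball so large that the holes of all subcollections are unchanged.

For a collection $\mathcal K$, let $C_p$ be the $\mathbb Z_2$-vector space with one generator for each $(p+1)$-element subset of $\mathcal K$ and each connected component of its intersection. Define $\partial\colon C_p\to C_{p-1}$ by sending a component to the sum of the $p+1$ components that contain it when one object is omitted. Let $G(\mathcal K)=C_{d-1}/\partial C_d$.

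**Lemma 14.** *For a collection $\mathcal K$ of $n$ objects, the number of holes differs from $\dim G(\mathcal K)$ by $O(n^{d-1})$.*

*Proof.* By Alexander duality, the number of holes of the union $U$ is $\dim H_{d-1}(U;\mathbb Z_2)$. The objects can be triangulated simultaneously, so we have the spectral sequence
$$E^1_{p,q}=\bigoplus_{|J|=p+1}H_q\Big(\bigcap_{K\in J}K\Big)\ \Longrightarrow\ H_{p+q}(U).$$
Its bottom row is the complex $(C_p,\partial)$. All terms with $p\le d-2$ have dimension $O(n^{d-1})$. Hence $\dim H_{d-1}(U)=\dim E^\infty_{d-1,0}+O(n^{d-1})$.

The only differential that enters position $(d-1,0)$ is $\partial\colon C_d\to C_{d-1}$. All differentials that leave it end in terms with $p\le d-2$. So $E^\infty_{d-1,0}$ is a subspace of $G(\mathcal K)$ of codimension $O(n^{d-1})$. ∎

Now fix $s$, choose $\varepsilon$ with $d\varepsilon<1/s^{d-1}$, and let $\mathcal K$ be a $t$-grid in the class with $t$ large. By Lemmas 13 and 14, $\dim G(\mathcal K)=\Omega(t^{d-d\varepsilon})$. Choose a basis of $G(\mathcal K)$ among the generators of $C_{d-1}$. Each set of $d$ objects contributes $O(1)$ generators. By Erdős's theorem, some subcollection $\mathcal K'$ of $ds$ objects contributes at least $s^d$ basis elements.

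These elements are independent in $G(\mathcal K')$, because their images under the natural map $G(\mathcal K')\to G(\mathcal K)$ are independent. By Lemma 14, the union of $\mathcal K'$ has at least $s^d-O(s^{d-1})$ holes. ∎

## 9 Cross-Sections and Applications

### 9.1 Proof of Theorem 3

Consider the points that lie on two given boundaries and outside $2s-2$ further given objects. Their heights form a union of at most $c=c(b,s)$ intervals. Set $q=4cs^2+1$ and $m=(2q)^3$, and let $t$ be a large multiple of $m$.

At a witness, one of the three intersection curves crosses the horizontal plane transversally. The witness is thus an isolated point of the intersection of this plane with two boundaries. Hence at most $O(t^2)$ witnesses have the same height.

Sort the $t^3$ witnesses by height, and divide them into $m$ consecutive groups of equal size. For large $t$, the height range of each group has positive length. Consequently, every height lies in at most two ranges.

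Regard each group as a subset of $\{1,\dots,t\}^3$. By the Loomis–Whitney inequality, the sizes of its three coordinate projections have product at least $(t^3/m)^2$, and therefore sum at least $3t^2m^{-2/3}$. Summing over the groups, we find two rows such that a pair of objects from these rows has witnesses in at least $m^{1/3}=2q$ groups on average.

At least $qt^2/m$ pairs therefore have witnesses in at least $q$ groups, and at least $2^{-m}qt^2/m$ of these pairs use the same set of groups. By Erdős's theorem, we can select $s$ objects from each of the two rows so that all $s^2$ pairs have witnesses in the same $q$ groups.

For each of these pairs, consider the heights at which the two boundaries meet outside the other selected objects. This set meets all $q$ ranges. The intervals that make up these $s^2$ sets have at most $2cs^2$ endpoints, which lie in at most $4cs^2<q$ ranges. So some range is contained in all $s^2$ sets.

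By Sard's theorem, all but finitely many horizontal planes are transversal to all boundary cells and their intersections. At each such height in this range, the cross-sections of the selected objects are in general position and form an $s$-grid. ∎

### 9.2 Proof of Corollary 4

A planar set is *locally $\gamma$-fat* if the following holds for every disk that is centered in the set and does not contain it: the component of their intersection that contains the center covers at least a $\gamma$-fraction of the disk. The union of $n$ such sets of bounded complexity has $n2^{O(\log^*n)}$ vertices [5], and the union of $n$ pseudo-disks has $O(n)$ vertices [17]. Neither class contains large grids.

**(a)** The traces of the moving objects in space-time contain no large grid, by Theorem 3. Now apply Theorem 1.

**(b)** Parametrize the orientation $\theta$ by $\tan(\theta/2)$. For a fixed orientation, the sets of translations forbidden by the individual obstacles are pseudo-disks [17]. So (a) applies.

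**(c)** The tube of radius $R$ around a curve is the set of points at distance at most $R$ from it. By Theorem 1, it suffices to exclude very large grids of tubes. Suppose that we have one.

Divide each curve into $O(1)$ compact arcs, possibly single points, such that all chords of an arc are within angle $0.01$ of one direction from a fixed finite set. Each tube is the union of the tubes around its arcs. After refining the sheets and restoring general position, each tube coincides near each of its witnesses with one of these smaller tubes. Color each witness by the indices and directions of its three arcs. Erdős's theorem, applied to the most frequent color, gives a large grid of smaller tubes in which each row has a single direction $e_i$.

A random unit vector $\nu$ satisfies $|\langle\nu,e_i\rangle|<0.3$ with probability $0.3$. So we can choose the vertical direction $\nu$ with $|\langle\nu,e_i\rangle|\ge0.3$ for $i=1,2,3$. Every arc then has the form $(c(z),z)$ with a $4$-Lipschitz function $c$.

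The cross-section of its tube at height $h$ is the union of the disks $D_z$ with center $c(z)$ and radius $\rho(z)=\sqrt{R^2-(h-z)^2}$. Let $z^*$ be the parameter closest to $h$. For $z'$ between $z$ and $z^*$ we have
$$\rho(z')\ge\max\{\rho(z),\,|z-z'|\}.$$
In particular, the cross-section has diameter at most $10\rho(z^*)$.

Consider a disk of radius $u\le10\rho(z^*)$ centered at a point $p\in D_z$. If $\rho(z)\ge u/10$, then $D_z$ contains a disk of radius $u/10$ that contains $p$. Otherwise, move $z'$ from $z$ towards $z^*$ until $\rho(z')=u/10$. All disks met on the way stay within distance $6u/10$ of $p$. In both cases, the component of $p$ contains a disk of radius $u/10$. Thus the cross-sections are locally $\frac1{100}$-fat, which contradicts Theorem 3.

**(d)** Suppose that there is a very large grid of cones. If a cone has half-aperture $\varphi$ and its axis makes the angle $\psi$ with the vertical, then its horizontal sections have eccentricity $\sin\psi/\cos\varphi$. For a random vertical direction, $|\cos\psi|$ is uniform in $[0,1]$. Hence $|\sin\psi-\cos\varphi|\le1/400$ holds with probability at most $1/10$.

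By Markov's inequality, there is a direction for which at least half of the cones in each row have eccentricity differing from $1$ by at least $1/400$. These cones contain a large grid. Their sections are ellipses of bounded aspect ratio, or convex regions bounded by hyperbola branches whose opening angles are bounded away from zero. After clipping by huge disks, all of them are locally $\gamma$-fat for an absolute constant $\gamma>0$. This again contradicts Theorem 3, and Theorem 1 gives the bound. ∎
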